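\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{intu}{Intuition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\dn}[1]{\langle W\rangle_{#1}}

\begin{document}

\title[Carleson's problem for convex symbols]{Carleson's problem for convex symbols and fractal $L^2$ estimates without curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$, and let $P$ be a convex symbol on $\R^n$, homogeneous of degree greater than one, smooth and positive away from the origin. We prove that $e^{itP(D)}f\to f$ almost everywhere for every $f\in H^s(\R^n)$ with $s>\frac n{2(n+1)}$. The Hessian of $P$ may degenerate to any order, and the exponent is optimal for this class. The proof rests on an affine invariant weighted $L^2$ estimate for all smooth convex hypersurfaces and all smooth surfaces in $\R^3$. For such hypersurfaces of finite type $k$ in $\R^d$, it also gives the optimal exponent $\alpha-1+\frac{2(d-\alpha)}{dk}$ for the average Fourier decay of $\alpha$-dimensional measures, $d-1\le\alpha\le d$.
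\end{abstract}

\maketitle

\section{Introduction}

For a real symbol $\Phi$ on $\R^n$, the dispersive equation $iu_t+\Phi(D)u=0$ with initial datum $f$ is solved by
$$
e^{it\Phi(D)}f(x)=(2\pi)^{-n}\int e^{i(x\cdot\xi+t\Phi(\xi))}\widehat f(\xi)\,d\xi .
$$

Carleson's problem \cite{C} asks how large $s$ must be for $e^{it\Phi(D)}f$ to converge to $f$ almost everywhere as $t\to0$, for all $f\in H^s(\R^n)$. For $\Phi=|\xi|^2$ the critical exponent is $\frac n{2(n+1)}$. This is due to Carleson and Dahlberg--Kenig \cite{DK} for $n=1$, and to Bourgain \cite{B}, Du--Guth--Li \cite{DGL} and Du--Zhang \cite{DZ} for $n\geq 2$. Cho and Ko \cite{CK} extended the positive result to symbols with positive definite Hessian.

Much less is known once the curvature is allowed to vanish. For symbols of principal type, $s>\frac12$ suffices \cite{BAD,EPV}. This cannot be lowered for $\xi_1^2-\xi_2^2$ \cite{RVV}; see \cite{Chu} for non-convex examples of higher degree. The model convex symbol is $\xi_1^k+\dots+\xi_n^k$ with $k$ even, for which An, Chu and Pierce \cite{ACP} proved that $s\ge\frac14+\frac{n-1}{4((k-1)n+1)}$ is necessary. When $n=2$, Li, Zhao and Zhao \cite{LZZ} proved convergence for $s>\frac12-\frac1{3k}$. The decoupling inequalities needed to apply their method to diagonal phases in higher dimensions are in \cite{GLZZ}. The exponent in \cite{LZZ} tends to $\frac12$ as the degeneracy increases, which leaves open whether vanishing curvature forces a loss of regularity for convex symbols.

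We show that it does not.

\begin{theorem}\label{thm-pc}
Let $n\ge2$ and $a>1$. Let $P$ be convex on $\R^n$, homogeneous of degree $a$, and smooth and positive on $\R^n\setminus\{0\}$. Let $\Phi=P+P_1$, where $P_1$ is a real $C^1$ function with $|P_1(\xi)|+|\xi||\nabla P_1(\xi)|\lesssim(1+|\xi|)^{a-1}$. If $f\in H^s(\R^n)$ and $s>\frac n{2(n+1)}$, then $e^{it\Phi(D)}f\to f$ almost everywhere as $t\to0$.
\end{theorem}

This covers every real polynomial whose leading form is convex and of principal type. Since Schwartz functions are dense in $H^s$, it follows from a maximal estimate.

\begin{theorem}\label{thm-max}
For $\Phi$ and $s$ as in Theorem \ref{thm-pc},
$$
\Big\|\sup_{t\in\R}|e^{it\Phi(D)}f|\Big\|_{L^2(B(0,1))}\le C\|f\|_{H^s(\R^n)} .
$$
\end{theorem}

\begin{remark}
By Bourgain's counterexample for $|\xi|^2$, the number $\frac n{2(n+1)}$ is the critical exponent of the whole class. We do not determine the critical exponent of each individual symbol. For $\xi_1^4+\xi_2^4$, for example, the upper bound drops from $\frac5{12}$ to $\frac13$, while the lower bound of \cite{ACP} is $\frac27$.
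\end{remark}

We now state the weighted estimate behind these theorems. Put $d=n+1\ge3$. Let $\Omega_0\subset\R^n$ be a convex body, that is, a compact convex set with non-empty interior. A real function $\varphi$ is \emph{admissible} if it is smooth on an open convex neighborhood of $\Omega_0$ and, when $n\ge3$, convex there. For a convex body $\Omega\subset\Omega_0$ and $R>0$, define
\begin{align*}
N_R(\Omega)&=\{(\xi,\lambda):\xi\in\Omega,\ |\lambda-\varphi(\xi)|\le R^{-1}\},\\
h(\Omega)&=R^{-1}+\min_{\ell\text{ affine}}\ \max_\Omega|\varphi-\ell|,\\
T(\Omega)&=\{z\in\R^d:|z\cdot(\zeta-\zeta')|\le1\text{ for all }\zeta,\zeta'\in N_R(\Omega)\}.
\end{align*}
Thus $h(\Omega)$ is the thickness of the cap over $\Omega$, and $T(\Omega)$ is its dual body. For a symmetric convex body $T\subset\R^d$ and a bounded measurable $W\ge0$, write
$$
A_TW(z)=\frac1{|T|}\int_{z+T}W,\qquad \dn T=\sup_zA_TW(z),
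$$
and set
\begin{equation}\label{def-D}
\cD(\Omega)=\sup_{\Omega'\subset\Omega}\Big(\dn{T(\Omega')}\,\dn{Rh(\Omega')T(\Omega')}\Big)^{1/d},
\end{equation}
where $\Omega'$ ranges over convex bodies.

\begin{theorem}\label{thm-main}
Let $\varphi$ be admissible and $\e>0$. There is a constant $C=C(\varphi,\Omega_0,\e)$ with the following property. If $R\ge1$, $w\ge0$ is bounded and measurable, $W=w^{d/2}$, and $F\in L^2(\R^d)$ has spectrum in $N_R(\Omega_0)$, then
$$
\int|F|^2w\le CR^\e\,\cD(\Omega_0)\,\|F\|_2^2 .
$$
\end{theorem}

We say that $\varphi$ has \emph{type at most} $k$ if for every $\xi\in\Omega_0$ and $v\neq0$ there is $2\le j\le k$ with $\partial_v^j\varphi(\xi)\ne0$. In other words, no line has contact of order greater than $k$ with the graph.

\begin{corollary}\label{cor-frac}
Let $\varphi$ be admissible and of type at most $k$, and let $0<\alpha\le d$. Suppose that $0\le w\le1$ and $\int_{B(z,r)}w\le r^\alpha$ for all balls. For $F$ as above,
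$$
\int|F|^2w\le C_\e R^{-\frac{2(d-\alpha)}{dk}+\e}\|F\|_2^2 .
$$
\end{corollary}

For $k=2$ this is the fractal $L^2$ estimate of \cite{DZ}. For larger $k$, the closest earlier result we know is that of \cite{LZZ} on the surface $\xi_1^k+\xi_2^k$. We will see that the exponent in Corollary \ref{cor-frac} is optimal for $d-1\le\alpha\le d$. This determines the worst average Fourier decay rate among admissible hypersurfaces of type $k$ (Theorem \ref{thm-decay}), and the worst exponent of the associated maximal function, which is $\frac12-\frac1{dk}$ (Theorem \ref{thm-type}). In particular, homogeneity is essential in Theorem \ref{thm-pc}: it forces the flat directions of the graph to be horizontal.

The proof of Theorem \ref{thm-main} is a broad--narrow induction in the sense of Bourgain and Guth \cite{BG}. We use the technique of Du and Zhang \cite{DZ} of running the induction in $L^{2d/(d-2)}$, where the narrow part can be decoupled in dimension $d-1$. Related weighted formulations for curved hypersurfaces appear in \cite{CIW,K}. The reduction to polynomials, renormalized at each step, comes from the decoupling theory of Yang and Li--Yang \cite{Y,LY}. Without curvature, the narrow frequencies lie near a variety that may be singular, and on which the surface may be flat. We stratify this variety and decouple each stratum at its own scale; compare the treatment of subvarieties in \cite{GZK}. A compactness argument then makes one step of the induction uniform. The only deep inputs are the theorems of Bourgain--Demeter \cite{BD} and Bennett--Carbery--Tao \cite{BCT}.

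Section \ref{sec-app} deduces the other results from Theorem \ref{thm-main}, which is proved in Section \ref{sec-pf}.

\medskip
\noindent\textbf{Notation.} Points of $\R^d$ are written $z=(x,t)$ and frequencies $\zeta=(\xi,\lambda)$. The spectrum of a function is the support of its Fourier transform. We put $B_r=B(0,r)\subset\R^d$ and $\omega(z)=(1+|z|)^{-2d}$. If $F$ has spectrum in a fixed ball, then $|F|^2\lesssim|F|^2*\omega$. Here $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$.

\section{Applications of Theorem \ref{thm-main}}\label{sec-app}

Two elementary density bounds will be used.

\begin{lemma}\label{lem-dens}
Let $0\le w\le1$, let $W=w^{d/2}$, and let $T$ be a symmetric convex body.
\begin{enumerate}
\item[(a)] If $\int w(x,t)\,dt\le1$ for all $x$, and $(0,L)\in T$ with $L>0$, then $\dn T\lesssim L^{-1}$.
\item[(b)] If $\int_{B(z,\rho)}w\le\rho^\alpha$ for all balls, and $B_r\subset T$, then $\dn T\lesssim r^{\alpha-d}$.
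\end{enumerate}
\end{lemma}

\begin{proof}
Note that $W\le w$. Let $T'$ be the projection of $T$ to $\R^n$. The length of the vertical chords of $T$ is a concave function on $T'$, and is at least $2L$ at the origin. Hence $|T|\ge2L|T'|/d$, whereas $\int_{z+T}w\le|T'|$. This proves (a). For (b), cover $T$ by $O(|T|r^{-d})$ balls of radius $r$.
\end{proof}

Let $t(x)$ be a measurable function and let $F$ have spectrum in a fixed ball. Then
\begin{equation}\label{eq-lin}
\int_{\R^n}|F(x,t(x))|^2dx\lesssim\int|F|^2w,\qquad w(z)=c\int_{\R^n}\omega\big(z-(x,t(x))\big)\,dx .
\end{equation}
If $c$ is a small constant, this weight satisfies $0\le w\le1$, the hypothesis on $w$ in (a), and the one in (b) with $\alpha=n$.

\subsection{The maximal estimate for convex symbols}

\begin{proof}[Proof of (Theorem \ref{thm-main} $\Rightarrow$ Theorem \ref{thm-max})]
Bounded frequencies are handled by Cauchy--Schwarz. Frequencies $|\xi|\sim R\gg1$ rescale to $|\xi|\sim1$, and the symbol becomes $\Phi_R(\xi)=R^{-a}\Phi(R\xi)$. This is $P+O(R^{-1})$ in $C^1$ on the annulus. After a finite decomposition, it suffices to show that $u=e^{it\Phi_R(D)}f$ satisfies
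\begin{equation}\label{eq-loc}
\int_{|x|\le R}\sup_t|u(x,t)|^2dx\lesssim R^{\frac n{n+1}+\e}\|f\|_2^2
\end{equation}
when $\widehat f$ is supported in $\frac12\Omega_0$. Here $\Omega_0$ is a small ball in the annulus and $\frac12\Omega_0$ is the concentric ball of half the radius.

Since $\nabla P\neq0$, we may assume after a rotation that $\partial_1\Phi_R\gtrsim1$ on $\Omega_0$. The substitution $\xi_1\mapsto\Phi_R(\xi)$ and Plancherel's theorem give
$$
\sup_{x_1}\int|u|^2\,dx_2\cdots dx_n\,dt\lesssim\|f\|_2^2 .
$$
Take a Schwartz function $\vartheta$ with spectrum in the unit ball and $|\vartheta|\ge1$ on the unit ball, and put $F(x,t)=\vartheta(x/R)u(x,t)$. Then $\|F\|_2^2\lesssim R\|f\|_2^2$. Moreover $F$ has spectrum in $N_{R'}(\Omega_0)$, formed with $\varphi=P$ and some $R'\sim R$. It therefore suffices to prove $\cD(\Omega_0)\lesssim R^{-1/d}$ for the weight in \eqref{eq-lin}.

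Let $\Omega\subset\Omega_0$ be a convex body and $h=h(\Omega)$. The function $\varrho=P^{1/a}$ is the gauge of the convex set $\{P\le1\}$. So it is convex, and $\varrho\sim1$ on $\Omega_0$. For $\xi,\eta\in\Omega$,
\begin{align*}
4h&\ge P(\xi)+P(\eta)-2P\Big(\frac{\xi+\eta}2\Big)\\
&\ge\varrho(\xi)^a+\varrho(\eta)^a-2\Big(\frac{\varrho(\xi)+\varrho(\eta)}2\Big)^a
\gtrsim|\varrho(\xi)-\varrho(\eta)|^2\gtrsim|P(\xi)-P(\eta)|^2 .
\end{align*}
Since $R^{-1}\lesssim h\lesssim1$, the vertical extent of $N_{R'}(\Omega)$ is $O(h^{1/2})$. Thus $T(\Omega)$ contains a point $(0,L)$ with $L\sim h^{-1/2}$. By Lemma \ref{lem-dens}(a),
$$
\dn{T(\Omega)}\,\dn{R'hT(\Omega)}\lesssim h^{1/2}\cdot\frac{h^{1/2}}{Rh}=R^{-1}.
$$
Theorem \ref{thm-main} and \eqref{eq-lin} now give \eqref{eq-loc}.
\end{proof}

\subsection{Hypersurfaces of finite type}

\begin{proof}[Proof of (Theorem \ref{thm-main} $\Rightarrow$ Corollary \ref{cor-frac})]
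By compactness, $\sum_{j=2}^k|\partial_v^j\varphi(\xi)|\gtrsim1$ for $\xi\in\Omega_0$ and $|v|=1$. On a segment of length $b\le1$ in $\Omega_0$, the Taylor polynomial of degree $k$ is therefore at distance $\gtrsim b^k$ from the affine functions. The remainder is $O(b^{k+1})$. Taking $b$ to be a small multiple of $\operatorname{diam}\Omega$, we get $h:=h(\Omega)\gtrsim(\operatorname{diam}\Omega)^k$.

It follows that $N_R(\Omega)$ has diameter $O(h^{1/k})$, so $T(\Omega)\supset B_r$ with $r\sim h^{-1/k}$. Using Lemma \ref{lem-dens}(b), $k\ge2$ and $h\ge R^{-1}$, we obtain
$$
\dn{T(\Omega)}\,\dn{RhT(\Omega)}\lesssim\big(R^{-1}h^{\frac2k-1}\big)^{d-\alpha}\le R^{-\frac{2(d-\alpha)}k}.\qedhere
$$
\end{proof}

Let
$$
Ef(x,t)=\int_{\Omega_0}e^{i(x\cdot\xi+t\varphi(\xi))}f(\xi)\,d\xi .
$$
Our extremal example is $\varphi_k(\xi)=|\xi'|^2+\xi_n^k$ on the unit ball, where $\xi=(\xi',\xi_n)$. It has type at most $k$, and it is admissible if $k$ is even or $n=2$.

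\medskip
\noindent\textbf{(I) Average Fourier decay.}
For a positive measure $\mu$ on the unit ball of $\R^d$, let $\|\mu\|$ be its mass and $c_\alpha(\mu)=\sup_{z,r}r^{-\alpha}\mu(B(z,r))$. Let $\beta(\varphi,\alpha)$ be the supremum of all $\beta$ such that
\begin{equation}\label{eq-decay}
\int_{\Omega_0}|\widehat\mu(R\xi,R\varphi(\xi))|^2d\xi\le C_\beta\|\mu\|c_\alpha(\mu)R^{-\beta}
\end{equation}
for all $\mu$ and all $R\ge1$. For the history of this problem on spheres, see \cite{M,W,LR,DZ}.

\begin{theorem}\label{thm-decay}
If $\varphi$ is admissible and of type at most $k$, then
$$
\beta(\varphi,\alpha)\ge\alpha-1+\frac{2(d-\alpha)}{dk},\qquad0<\alpha\le d .
$$
If $\varphi_k$ is admissible, equality holds for $\varphi=\varphi_k$ and $d-1\le\alpha\le d$.
\end{theorem}

\noindent\textbf{(II) Maximal functions for phases of finite type.}

\begin{theorem}\label{thm-type}
If $\varphi$ is admissible and of type at most $k$, then
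$$
\Big\|\sup_{|t|\le R}|Ef(\cdot,t)|\Big\|_{L^2(\R^n)}\le C_\e R^{\frac12-\frac1{dk}+\e}\|f\|_2 .
$$
For $\varphi=\varphi_k+\xi_n$ the exponent $\frac12-\frac1{dk}$ cannot be lowered.
\end{theorem}

\begin{proof}[Proof of the estimates in Theorems \ref{thm-decay} and \ref{thm-type}]
Let $F(x,t)=\vartheta(t/R)Ef(x,t)$, with $\vartheta$ as before but in one variable. Then $F$ has spectrum in $N_R(\Omega_0)$ and $\|F\|_2^2\lesssim R\|f\|_2^2$. The estimate in Theorem \ref{thm-type} follows from \eqref{eq-lin} and Corollary \ref{cor-frac} with $\alpha=n$.

By duality, \eqref{eq-decay} is equivalent to
\begin{equation}\label{eq-dual}
\Big|\int Ef(Rz)\,d\mu(z)\Big|^2\lesssim\|\mu\|c_\alpha(\mu)R^{-\beta}\|f\|_2^2 .
\end{equation}
For a small constant $c$, the weight $w(y)=c\,c_\alpha(\mu)^{-1}R^\alpha\int\omega(y-Rz)\,d\mu(z)$ satisfies the hypotheses of Corollary \ref{cor-frac}. Hence
$$
\int|Ef(Rz)|^2d\mu(z)\lesssim c_\alpha(\mu)R^{-\alpha}\int|F|^2w\lesssim c_\alpha(\mu)R^{1-\alpha-\frac{2(d-\alpha)}{dk}+\e}\|f\|_2^2 ,
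$$
and Cauchy--Schwarz gives \eqref{eq-dual}.
\end{proof}

\begin{proof}[Proof of sharpness]
We adapt the lattice examples of \cite{BBCRV,B}. Let $0<c_1\ll c\ll1$ be constants and $d-1\le\alpha\le d$. Put $L=R^{1/k}$ and $N=\max(1,c_1L^{(d-\alpha)/d})$, so that $N^2\le L$. Define
\begin{align*}
\Lambda&=\big\{\xi:\operatorname{dist}\big(\xi',N^{-1}\Z^{n-1}\cap B(0,\tfrac12)\big)\le c/R,\ \ 0\le\xi_n\le c/L\big\},\\
X&=\big\{(x,t)\in B_R:\operatorname{dist}\big((x',t),2\pi(N\Z^{n-1}\times N^2\Z)\big)\le c,\ \ |x_n|\le L\big\}.
\end{align*}
For $\xi\in\Lambda$ and $(x,t)\in X$ we have $x\cdot\xi+t\varphi_k(\xi)\in2\pi\Z+O(c)$. So the operator $E_k$ associated with $\varphi_k$ satisfies $\operatorname{Re}E_k1_\Lambda\ge|\Lambda|/2$ on $X$. Also
$$
|\Lambda|\sim(N/R)^{n-1}L^{-1},\qquad|X|\sim L(R/N)^{n-1}RN^{-2}.
$$

For $r\ge1$,
$$
|X\cap B(z,r)|\lesssim\min(r,L)(1+r/N)^{d-2}(1+r/N^2).
$$
This is $\lesssim r^{d-1}$ for $r\le N^2$, is $\lesssim r^dL^{\alpha-d}$ for $N^2\le r\le L$, and is $\lesssim r^{d-1}L^{\alpha-d+1}$ for $r\ge L$. In each range it is $\lesssim r^\alpha$. So the measure $\mu(A)=R^{-\alpha}|X\cap RA|$ has $c_\alpha(\mu)\lesssim1$. Testing \eqref{eq-dual} with $f=1_\Lambda$ gives
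$$
R^{-\beta}\gtrsim R^{-\alpha}|X||\Lambda|\sim R^{1-\alpha}N^{-2}.
$$
This is the required upper bound for $\beta(\varphi_k,\alpha)$.

For Theorem \ref{thm-type}, take $\alpha=n$ and $R$ large. Let $M=\lceil C_0N\rceil$ with $C_0\gg c^{-1}$, and let $b=N^{-1}(M^{-1},M^{-2},\dots,M^{1-n})$. If $f$ is the indicator of $\Lambda+(b/2,0)$ and $\varphi=\varphi_k+\xi_n$, then
$$
|Ef(x,t)|=|E_k1_\Lambda(x'+tb,\,x_n+t,\,t)| .
$$
Fix $|x|\le R/4$ and consider the times $t=2\pi N^2j$ with $j\in\Z$. If $c_1$ is small enough, at least $M^{n-1}$ consecutive values of $j$ satisfy $|x_n+t|\le L$. Expanding $j$ in base $M$ shows that the corresponding points $jNb$ are $O(1/M)$-dense modulo $\Z^{n-1}$. One of these times therefore puts $(x'+tb,x_n+t,t)$ in $X$. Consequently
$$
\Big\|\sup_{|t|\le R}|Ef|\Big\|_2^2\Big/\|f\|_2^2\gtrsim R^n|\Lambda|\sim R^{1-\frac2{dk}} .\qedhere
$$
\end{proof}

\section{Main inductive proposition and proof of Theorem \ref{thm-main}}\label{sec-pf}

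From now on $p=\frac{2d}{d-2}$, so that $\frac2d+\frac2p=1$. The quantity on which we induct is
$$
I_T(F)=\sup_{v\in\R^d}\int\big(A_TW(z+v)\big)^{2/d}\big(A_T|F|^p(z)\big)^{2/p}dz .
$$
The supremum over translations will absorb all Schwartz tails. Since $\int g=\int A_Tg$, H\"older's inequality gives
\begin{equation}\label{eq-start}
\int|F|^2w\le I_T(F)\qquad\text{when }W=w^{d/2}.
\end{equation}
If $T\subset CT'$, then, with constants depending only on $C$ and $d$,
\begin{equation}\label{eq-mono}
I_T(F)\lesssim I_{T'}(F),\qquad\dn{T'}\lesssim\dn T .
\end{equation}
The second bound follows by covering $T'$ with $O(|T'|/|T|)$ translates of $T$. For the first, we may assume $C\ge1$. Average the integrand of $I_T$ over $CT'$, and apply H\"older's inequality together with $A_{CT'}A_T\le2^dA_{2CT'}$. This gives $I_T\le2^dI_{2CT'}$. Now cover $2CT'$ by $O(1)$ translates of $T'$ and use the subadditivity of the powers $2/d$ and $2/p$.

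\begin{proposition}\label{prop-main}
Let $n,m\ge2$ and $\e>0$. There are constants $K,C_*\ge1$, depending only on $n,m,\e$, such that the following holds. Let $\varphi$ be a real polynomial of degree at most $m$, convex on $\R^n$ if $n\ge3$. Let $\Omega$ be a convex body, $R>0$, and $W\ge0$ bounded and measurable. If $F\in L^2$ has spectrum in $N_R(\Omega)$, then
\begin{equation}\label{eq-prop}
I_{KT(\Omega)}(F)\le C_*\big(Rh(\Omega)\big)^\e\,\cD(\Omega)\,\|F\|_2^2 .
\end{equation}
\end{proposition}

\begin{proof}[Proof of (Proposition \ref{prop-main} $\Rightarrow$ Theorem \ref{thm-main})]
Let $m>n/\e$ be even, with $m\geq4$. Intersect $\Omega_0$ with a grid of cubes of side $R^{-1/m}$. By Cauchy--Schwarz, at the cost of a factor $O(R^\e)$, we may assume that $F$ has spectrum in $N_R(\Omega)$ for one of the resulting bodies $\Omega$.

Pick $\xi_0\in\Omega$, let $q$ be the Taylor polynomial of $\varphi$ of degree $m-1$ at $\xi_0$, and put
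$$
\tilde\varphi(\xi)=q(\xi)+C|\xi-\xi_0|^m .
$$
If $\varphi$ is convex, then $D^2q(\xi)\ge-C'|\xi-\xi_0|^{m-2}\,\mathrm{Id}$ on all of $\R^n$. This follows from Taylor's theorem in a fixed ball around $\xi_0$, and from the degree of $q$ outside it. So $\tilde\varphi$ is convex on $\R^n$ for a suitable $C=C(\varphi,m)$.

On $\Omega$ we have $\varphi-\tilde\varphi=O(R^{-1})$. Hence $F$ has spectrum in the set $N_{R'}(\Omega)$ formed with $\tilde\varphi$, for some $R'\sim R$. For each $\Omega'\subset\Omega$, the thicknesses $h(\Omega')$ for $(\varphi,R)$ and for $(\tilde\varphi,R')$ are comparable. So are the two dual bodies, because both lie in a slab $|t|\lesssim R$. By \eqref{eq-mono}, the two quantities $\cD(\Omega)$ are comparable. The theorem now follows from \eqref{eq-start} and \eqref{eq-prop}.
\end{proof}

We prove Proposition \ref{prop-main} by induction on the dyadic size of $Rh(\Omega)\ge1$. The constants are chosen in the following order: a small $\delta_0$, then $K$, then a large $C_0$, and finally $C_*$. Implicit constants depend only on $n,m,\e$ unless we say otherwise.

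\emph{Base case.} Suppose that $Rh\le C_0$, where $h=h(\Omega)$, and let $T=T(\Omega)$. In linear coordinates in which $T$ is comparable to $B_1$, the spectrum of $F$ has diameter $O(1)$. Therefore $\int\sup_{z+KT}|F|^2dz\lesssim_K\|F\|_2^2$. Since $\dn T\le(Rh)^d\dn{RhT}$, we get
$$
I_{KT}(F)\lesssim_K\dn T^{2/d}\|F\|_2^2\le C_0\,\cD(\Omega)\|F\|_2^2 .
$$

\emph{Normalization.} Suppose that $Rh>C_0$. Inequality \eqref{eq-prop} is invariant under affine changes of $\xi$, under adding an affine function to $\varphi$, and under $(\varphi,R)\mapsto(\varphi/b,bR)$ for $b>0$. Indeed, each of these acts on $F$ by a modulation and a linear change of variables. It preserves $\cD$ and every number $Rh(\Omega')$, and it multiplies both sides of \eqref{eq-prop} by the same Jacobian.

By John's theorem we may thus assume that $B(0,1)\subset\Omega\subset B(0,n)$ and $\varphi\in\cP$. Here $\cP$ is the compact set of polynomials $\psi$ of degree at most $m$, convex if $n\ge3$, with
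$$
\psi(0)=0,\qquad\nabla\psi(0)=0,\qquad\max_{|\xi|\le1}|\psi(\xi)|=1 .
$$
All norms on a finite dimensional space are equivalent. Hence, after normalization,
\begin{equation}\label{eq-norm}
h(\Omega)\sim1,\qquad R\gtrsim C_0,\qquad cB_1\subset T(\Omega)\subset CB_1 .
\end{equation}

\begin{intu}
We need only one step of a decomposition. That step may lose $\delta^{-\e/2}$ on a piece of thickness $\delta$, since the induction then gains $\delta^\e$. It does not matter how small the pieces are, or whether they all have the same size. So we can build the step for one polynomial at a time, with no control of the scales, and recover uniformity from the compactness of $\cP$.
\end{intu}

\subsection{Decoupling near a variety}\label{sec-var}

Fix $\psi\in\cP$. Let $V=\{v:\partial_v\psi\equiv0\}$, and let $\pi$ be the orthogonal projection onto $V^\perp\cong\R^r$. Then $r\ge1$ and $\psi=g\circ\pi$ for a polynomial $g$.

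If $\psi$ is convex, then $\nabla g$ is injective. Otherwise $g$ would be affine on a segment, and hence on a line. As $g\ge0$, it would be constant on that line. By convexity it would be constant on every parallel line, contrary to the definition of $V$.

For dyadic $\delta<1$ we define a family $\cT_\delta$ of open convex subsets of $\R^n$. It contains the sets $\pi^{-1}(3Q)$, where $Q$ is an open dyadic cube of side $\delta$ in $\R^r$. If $n=r=2$, we add some strips. A line on which $\psi$ is affine points along a zero of the leading form of $\psi$, so such lines have at most $m$ directions. For each of these directions, tile the plane by strips of width $\delta$, and add to $\cT_\delta$ the open triples of the strips that contain such a line.

Let $\tau^+$ be the closed $\delta$-neighborhood of $\tau\in\cT_\delta$. With constants depending only on $n$ and $m$,
\begin{equation}\label{eq-pieces}
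\sum_{\tau\in\cT_\delta}1_{\tau^+}\lesssim1,\qquad\min_{\ell\text{ affine}}\ \sup_{\tau^+\cap B(0,n)}|\psi-\ell|\lesssim\delta .
\end{equation}

For $G\in L^2\cap L^p$ and an open set $\tau\subset\R^n$, put
$$
[G]_\tau=\inf\big\{\|H\|_p:H\in L^2\cap L^p,\ \widehat H=\widehat G\text{ on }\tau\times\R\big\}.
$$
If a multiplier $\chi(\xi)$ vanishes outside $\tau$ and its kernel is a measure of total variation $A$, then $\|\chi(D)G\|_p\le A[G]_\tau$. Let $\mathcal G_\eta$ be the space of $L^2$ functions with spectrum in $\{|\xi|\le n+1,\ |\lambda-\psi(\xi)|\le\eta\}$.

We use the following form of the decoupling theorem.

\begin{theorem}[Bourgain--Demeter \cite{BD}]\label{thm-BD}
Let $\Psi$ be smooth with positive definite Hessian near a closed ball in $\R^j$, and let $2\le q\le\frac{2(j+2)}j$. Let $\{a_\theta\}$ be a smooth partition of unity adapted to a grid of cubes $\theta\subset\R^j$ of side $\sim\delta$. If $H$ has spectrum within $O(\delta^2)$ of the graph of $\Psi$ over the ball, then for every $\epsilon>0$,
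$$
\|H\|_q^2\le C\delta^{-\epsilon}\sum_\theta\|a_\theta(D)H\|_q^2 ,
$$
with $C$ independent of $\delta$ and $H$.
\end{theorem}

By Fubini's theorem and Minkowski's inequality, $H$ may also depend on further variables in which its spectrum is unrestricted. The exponent $q=p$ is allowed whenever $j\le n-1$.

\begin{lemma}\label{lem-var}
Let $Z\subset\R^r$ be compact and semialgebraic with $\dim Z\le n-1$, and let $\epsilon,\delta_0>0$. There are $\eta,\delta_1>0$ and $\chi\in C_c^\infty(\R^r)$, equal to $1$ near $Z$, such that
$$
\|\chi(\pi D)G\|_p^2\le\sum_{\delta_1\le\delta\le\delta_0}\delta^{-\epsilon}\sum_{\tau\in\cT_\delta}[G]_\tau^2\qquad\text{for all }G\in\mathcal G_\eta .
$$
\end{lemma}

\begin{proof}
We induct on $j=\dim Z$. If $Z$ is empty, take $\chi=0$. Otherwise there is a compact semialgebraic set $Z'\subset Z$ of smaller dimension (empty if $j=0$) such that $Z\setminus Z'$ is a smooth $j$-dimensional manifold \cite[Chapter 9]{BCR}. Near each point of $Z\setminus Z'$, in suitable orthonormal coordinates $u=(u',u'')\in\R^j\times\R^{r-j}$, the set $Z$ is a graph $u''=\gamma(u')$. Its lift is
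$$
\Gamma(u')=\big(u',\gamma(u'),g(u',\gamma(u'))\big).
$$
We claim that, after enlarging $Z'$, one of the following holds near each point of $Z\setminus Z'$:
\begin{enumerate}
\item[(i)] $j=0$;
\item[(ii)] $j\ge1$, and $L\circ\Gamma$ has positive definite Hessian for some linear functional $L$ on $\R^{r+1}$;
\item[(iii)] $n=r=2$, $j=1$, and $\Gamma$ is a line segment.
\end{enumerate}

Suppose that $n\ge3$ and $j\ge1$. Consider the semialgebraic set of points of $Z\setminus Z'$ at which $D^2g$ is degenerate on the tangent space of $Z$. If it had dimension $j$, it would contain a relatively open set on which this restricted form has constant rank less than $j$. There we could find a smooth non-vanishing tangent field $Y$ with $D^2g(Y,Y)=0$. Since $D^2g\ge0$, this forces $(D^2g)Y=0$. Then $\nabla g$ is constant along the integral curves of $Y$, contradicting injectivity. So the set has dimension less than $j$, and we add its closure to $Z'$. At a remaining point $u_0$, (ii) holds with $L(u,\lambda)=\lambda-\nabla g(u_0)\cdot u$.

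Suppose that $n=2$ and $j=1$. The set where the lifted curve has zero curvature is semialgebraic, so it consists of finitely many points and arcs. Add these points and the endpoints of these arcs to $Z'$. Inside the arcs (iii) holds; there are no such arcs if $r=1$, since $\deg g\ge2$. Elsewhere $\Gamma''\ne0$, and (ii) holds for any $L$ with $L(\Gamma'')>0$. This proves the claim.

Apply the induction hypothesis to $Z'$, with $\epsilon/2$ in place of $\epsilon$, and with $\delta_0$ decreased so that $\delta_0^{\epsilon/2}\le\frac12$. We obtain $\chi',\eta',\delta_1'$. The set $Z\cap\operatorname{supp}(1-\chi')$ is a compact subset of $Z\setminus Z'$. Cover it by finitely many charts as above, and choose $\beta_i\in C_c^\infty$ supported in these charts with $\sum\beta_i=1$ near it. Let $b$ be a bump function equal to $1$ near the origin. For a small dyadic $\delta<\min(\delta_0,\delta_1')$, put
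$$
\chi=\chi'+\sum_i\chi_i,\qquad\chi_i(u)=(1-\chi'(u))\,\beta_i(u)\,b\big(\delta^{-2}(u''-\gamma_i(u'))\big),
$$
where the last factor is omitted if $j=r$. Then $\chi=1$ near $Z$. Let $\eta=\min(\eta',\delta^2)$. We show that for $G\in\mathcal G_\eta$,
\begin{equation}\label{eq-stratum}
\|\chi_i(\pi D)G\|_p^2\le C\delta^{-\epsilon/2}\sum_{\tau\in\cT_\delta}[G]_\tau^2 ,
\end{equation}
where $C$ may depend on all previous choices, but not on $\delta$.

In cases (i) and (iii), $\chi_i\circ\pi$ is supported in a single $\tau\in\cT_\delta$. After an affine change of variables, $\chi_i$ has bounded support and bounded derivatives. So its kernel has $L^1$ norm $O(1)$, and \eqref{eq-stratum} follows.

In case (ii), consider the surjective linear map $(\xi,\lambda)\mapsto\big((\pi\xi)',L(\pi\xi,\lambda)\big)$ from $\R^d$ to $\R^{j+1}$. It sends the spectrum of $\chi_i(\pi D)G$ into the $O(\delta^2)$-neighborhood of the graph of $L\circ\Gamma$. Theorem \ref{thm-BD}, with cubes $\theta$ of side $c\delta$, gives
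$$
\|\chi_i(\pi D)G\|_p^2\le C\delta^{-\epsilon/2}\sum_\theta\|(a_\theta\chi_i)(\pi D)G\|_p^2 .
$$
For small $c$ and $\delta$, the support of $a_\theta\chi_i$ has diameter less than $\delta$. It therefore lies in some cube $3Q$, and each $Q$ arises from $O(1)$ cubes $\theta$. Fix $u_\theta\in\theta$ and substitute
$$
u'=u_\theta+\delta y',\qquad u''=\gamma_i(u_\theta)+\delta D\gamma_i(u_\theta)y'+\delta^2y''.
$$
In the variable $y$, the function $a_\theta\chi_i$ has bounded support and bounded derivatives. Its kernel thus has $L^1$ norm $O(1)$, which proves \eqref{eq-stratum}.

Finally,
$$
\|\chi(\pi D)G\|_p^2\le2\|\chi'(\pi D)G\|_p^2+C'\delta^{-\epsilon/2}\sum_{\tau\in\cT_\delta}[G]_\tau^2 .
$$
The factor $2$ is absorbed by our choice of $\delta_0$. Fix $\delta$ so small that $C'\le\delta^{-\epsilon/2}$, and take $\delta_1=\delta$.
\end{proof}

\subsection{The broad--narrow decomposition}

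Let $\nu(\xi)=(-\nabla\psi(\xi),1)$. Call a $d$-tuple of balls $U_1,\dots,U_d\subset\R^n$ \emph{$\kappa$-transverse} if $|\det(\nu(\xi_1),\dots,\nu(\xi_d))|\ge\kappa^d$ whenever $\xi_i\in3U_i$.

\begin{lemma}\label{lem-step}
Let $\psi\in\cP$ and $\delta_0>0$. There are $\eta,\delta_1,\kappa,C>0$ and a finite family of open balls of a common radius $\rho$ such that every $G\in\mathcal G_\eta$ satisfies
$$
\|G\|_p^2\le2\sum_{\delta_1\le\delta\le\delta_0}\delta^{-\e/2}\sum_{\tau\in\cT_\delta}[G]_\tau^2+C\sum_{(U_i)}\prod_{i=1}^d[G]_{U_i}^{2/d}.
$$
The last sum is over the $\kappa$-transverse tuples from the family.
\end{lemma}

\begin{proof}
For a unit vector $e=(e',e_d)\in\R^d$, let
$$
Z_e=\{u\in\R^r:|u|\le n+2,\ \nabla g(u)\cdot\pi e'=e_d\}.
$$
This set has dimension at most $n-1$. That is clear if $r<n$. If $r=n$, the polynomial $\partial_{e'}\psi-e_d$ cannot vanish identically: evaluation at $0$ would give $e_d=0$, and then $e'\in V=\{0\}$.

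Apply Lemma \ref{lem-var} to each $Z_e$, with $\epsilon=\e/2$. The resulting function $\chi\circ\pi$ equals $1$ on $\{|\xi|\le n+2:|\nu(\xi)\cdot\tilde e|\le\kappa_e\}$ for some $\kappa_e>0$ and all $\tilde e$ near $e$. By compactness of the sphere, finitely many of these functions suffice. So there are common values of $\eta$, $\delta_1$ and $\kappa\le2^{-d}$ such that, for every $e$, one of them equals $1$ on
$$
\{|\xi|\le n+2:|\nu(\xi)\cdot e|\le\kappa\}.
$$

Cover $\{|\xi|\le n+1\}$ by balls $U$ of a small radius $\rho$, with a subordinate smooth partition of unity $a_U$. Let $\nu_U$ be the value of $\nu$ at the center of $U$. Given $G$, choose $U_1$ to maximize $[G]_U$. Having chosen $U_1,\dots,U_i$ with $i<d$, choose $U_{i+1}$ to maximize $[G]_U$ among the balls with
$$
\operatorname{dist}\big(\nu_U,\operatorname{span}(\nu_{U_1},\dots,\nu_{U_i})\big)>\kappa/2 .
$$
If there is no such ball, stop and let $e$ be a unit vector orthogonal to this span. If the process reaches $U_d$, let $e$ be a unit vector orthogonal to $\nu_{U_1},\dots,\nu_{U_{d-1}}$. In that case $[G]_{U_1}\ge\dots\ge[G]_{U_d}$ and $|\det(\nu_{U_i})|\ge(\kappa/2)^{d-1}\ge2\kappa^d$. So the tuple is $\kappa$-transverse if $\rho$ is small.

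Let $\chi$ be the function attached to $e$. For small $\rho$, we have $\chi\circ\pi=1$ on every $U$ with $|\nu_U\cdot e|\le\kappa/2$. Therefore
$$
G=\chi(\pi D)G+\sum_{|\nu_U\cdot e|>\kappa/2}\big((1-\chi\circ\pi)a_U\big)(D)G .
$$
The sum is empty if the process stopped early. Otherwise each of its terms has $L^p$ norm at most $C[G]_U\le C[G]_{U_d}\le C\prod_i[G]_{U_i}^{1/d}$. Lemma \ref{lem-var} bounds the first term.
\end{proof}

We now make this step uniform. Fix $\delta_0$; its value is specified in Subsection \ref{sec-narrow}. To each $\psi\in\cP$ attach the data of Lemma \ref{lem-step}, and a neighborhood in $\cP$ so small that each $\varphi$ in it has two properties:
\begin{itemize}
\item $|\varphi-\psi|\le\min(\eta/2,\delta_1)$ on $B(0,n+1)$;
\item on each transverse tuple $3U_1,\dots,3U_d$, the determinant of the normals $(-\nabla\varphi,1)$ is at least $\kappa^d/2$ in absolute value.
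\end{itemize}
Finitely many of these neighborhoods cover $\cP$. Choose $K$ much larger than all the corresponding values of $\eta^{-1}$, $\delta_1^{-1}$ and $\rho^{-1}$. Then choose $C_0$ so large that $R\ge K$ in \eqref{eq-norm}.

Return to $\varphi$, $\Omega$ and $F$, and use the data of a polynomial $\psi$ whose neighborhood contains $\varphi$. Let $\phi$ have spectrum in $B_{1/2}$ and satisfy $\phi(y)\sim(1+|y|)^{-d^2}$. One can take the convolution of $(1+|y|)^{-d^2}$ with $|\vartheta|^2$, for a non-zero Schwartz function $\vartheta$ with spectrum in $B_{1/4}$. Put $\phi_z(y)=\phi((y-z)/K)$.

Let $F_\tau$ and $F_U$ be the sharp Fourier restrictions of $F$ to $\tau^+\times\R$ and to $2U\times\R$. The function $G=\phi_z^2F$ belongs to $\mathcal G_\eta$. Multiplication by $\phi_z^2$ moves frequencies by at most $1/K$, so
$$
[G]_\tau\le\|\phi_z^2F_\tau\|_p,\qquad[G]_U\le\|\phi_z^2F_U\|_p .
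$$
Moreover $(A_{B_K}|F|^p(z))^{2/p}\lesssim K^{-2d/p}\|G\|_p^2$. By Lemma \ref{lem-step}, \eqref{eq-mono} and \eqref{eq-norm},
\begin{equation}\label{eq-split}
I_{KT(\Omega)}(F)\le C_1(\mathrm{Narrow})+C_2(\mathrm{Broad}).
\end{equation}
Here $C_1$ depends only on $n$ and $m$, the constant $C_2$ does not depend on $C_*$, and
\begin{align*}
\mathrm{Narrow}&=\sum_{\delta_1\le\delta\le\delta_0}\delta^{-\e/2}\sum_{\tau\in\cT_\delta}\sup_v\int\big(A_{B_K}W(z+v)\big)^{2/d}K^{-2d/p}\|\phi_z^2F_\tau\|_p^2\,dz,\\
\mathrm{Broad}&=\max_{(U_i)}\ \sup_v\int\big(A_{B_K}W(z+v)\big)^{2/d}\prod_{i=1}^d\|\phi_z^2F_{U_i}\|_p^{2/d}\,dz .
\end{align*}

\subsection{Broad case}

In this subsection constants may depend on $K$ and on the finite collection of data fixed above. We use the multilinear restriction theorem, which requires no curvature.

\begin{theorem}[{Bennett--Carbery--Tao \cite[Theorem 1.16 and Lemma 2.2]{BCT}}]\label{thm-BCT}
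Let $S_1,\dots,S_d\subset\R^d$ be graphs over balls, with bounded $C^2$ norms, whose unit normals $\nu_i$ always satisfy $|\det(\nu_1,\dots,\nu_d)|\ge c>0$. If $H_i$ has spectrum within $O(R^{-1})$ of $S_i$, then for every ball $B$ of radius $R\geq1$,
$$
\int_B\prod_{i=1}^d|H_i|^{\frac2{d-1}}\le CR^\e\prod_{i=1}^d\big(R^{-1}\|H_i\|_2^2\big)^{\frac1{d-1}} .
$$
The constant depends only on $d$, $\e$ and the stated bounds.
\end{theorem}

Cover $\R^d$ by boundedly overlapping balls $B$ of radius $R$, with centers $z_B$. Put $\phi^B(y)=\phi((y-z_B)/R)$ and $H_i=\phi^BF_{U_i}$. The spectrum of $H_i$ lies within $O(R^{-1})$ of the graph of $\varphi$ over $3U_i$. For $z\in B$ we have $\phi_z\lesssim\phi^B$, because $K\le R$. Bernstein's inequality and the sampling theorem give, for a small constant $c$,
$$
\|\phi_z^2F_{U_i}\|_p^2\lesssim\|\phi_z^2F_{U_i}\|_2^2\lesssim\|\phi_zH_i\|_2^2\sim\sum_{y\in c\Z^d}\phi(y/K)^2|H_i(z+y)|^2 .
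$$
Raise this to the power $\frac1{d-1}$, which is subadditive, and note that $\sum_y\phi(y/K)^{2/(d-1)}$ converges. Applying Theorem \ref{thm-BCT} to translates of the $H_i$, we obtain
$$
\Big(\int_B\prod_i\|\phi_z^2F_{U_i}\|_p^{\frac2{d-1}}dz\Big)^{\frac{d-1}d}\lesssim R^{\e-1}\prod_i\|H_i\|_2^{2/d}\le R^{\e-1}\sum_i\|\phi^BF_{U_i}\|_2^2 .
$$
On the other hand, by \eqref{eq-mono} and \eqref{eq-norm},
$$
\Big(\int_B\big(A_{B_K}W(z+v)\big)^2dz\Big)^{1/d}\lesssim\big(\dn{B_K}\,R^d\dn{B_{2R}}\big)^{1/d}\lesssim R\,\cD(\Omega).
$$
Apply H\"older's inequality on each $B$ with exponents $d$ and $\frac d{d-1}$, and use $\sum_B(\phi^B)^2\lesssim1$. Since $h(\Omega)\sim1$, the result is
\begin{equation}\label{eq-broad}
\mathrm{Broad}\le C_3\big(Rh(\Omega)\big)^\e\,\cD(\Omega)\|F\|_2^2 ,
\end{equation}
with $C_3$ independent of $C_*$.

\subsection{Narrow case}\label{sec-narrow}

In this subsection constants depend only on $n,m,\e$. In particular they are independent of $\delta_0$ and $K$. Covering $\R^d$ by translates of $B_K$ gives
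$$
K^{-2d/p}\|\phi_z^2F_\tau\|_p^2\lesssim\sum_{y\in d^{-1}\Z^d}(1+|y|)^{-4d^2}\big(A_{B_K}|F_\tau|^p(z+Ky)\big)^{2/p}.
$$
The definition of $I_T$ includes a supremum over translations, so
$$
\mathrm{Narrow}\lesssim\sum_{\delta_1\le\delta\le\delta_0}\delta^{-\e/2}\sum_{\tau\in\cT_\delta}I_{B_K}(F_\tau).
$$

The function $F_\tau$ has spectrum in $N_R(\Omega_\tau)$, where $\Omega_\tau=\Omega\cap\tau^+$. If $\Omega_\tau$ has empty interior, then $F_\tau=0$. Otherwise $\Omega_\tau$ is a convex body with $T(\Omega)\subset T(\Omega_\tau)$ and $\cD(\Omega_\tau)\le\cD(\Omega)$. By \eqref{eq-pieces}, the bound $|\varphi-\psi|\le\delta_1$, and $R^{-1}\le\delta_1$, we have
$$
h(\Omega_\tau)\lesssim\delta\sim\delta\,h(\Omega).
$$
If $\delta_0$ is small, then $Rh(\Omega_\tau)\le\frac12Rh(\Omega)$ and the induction hypothesis applies to $\Omega_\tau$. Together with \eqref{eq-mono}, it gives
$$
I_{B_K}(F_\tau)\lesssim I_{KT(\Omega_\tau)}(F_\tau)\lesssim C_*\,\delta^\e\big(Rh(\Omega)\big)^\e\cD(\Omega)\|F_\tau\|_2^2 .
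$$
By \eqref{eq-pieces} and Plancherel's theorem, $\sum_{\tau\in\cT_\delta}\|F_\tau\|_2^2\lesssim\|F\|_2^2$. Summing over dyadic $\delta\le\delta_0$,
\begin{equation}\label{eq-narrow}
\mathrm{Narrow}\le C_4\,\delta_0^{\e/2}\,C_*\big(Rh(\Omega)\big)^\e\cD(\Omega)\|F\|_2^2 ,
\end{equation}
where $C_4=C_4(n,m,\e)$.

Choose $\delta_0$ so small that, in addition, $C_1C_4\delta_0^{\e/2}\le\frac12$. This fixes $K$, $C_0$, $C_2$ and $C_3$. Take $C_*$ larger than $2C_2C_3$ and than the constant from the base case. Then \eqref{eq-split}, \eqref{eq-broad} and \eqref{eq-narrow} give \eqref{eq-prop}. Proposition \ref{prop-main} is proved. \qed

\subsection{Remark}

Apart from the polynomial approximation, convexity was used only in Subsection \ref{sec-var}, to show that the strata are curved. When $n=2$ it can be dropped, because a straight stratum has one of finitely many directions. When $n\ge3$, a non-convex polynomial graph may contain lines in a continuum of directions, and the corresponding flat pieces no longer have bounded overlap. We do not know whether Theorem \ref{thm-main} holds for all smooth hypersurfaces in those dimensions.

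\end{document}
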